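\documentclass{gtart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\s}{\mathbf s}
\renewcommand{\t}{\mathbf t}

\begin{document}

\title{Symplectic rational blow-ups of del Pezzo surfaces are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symplectic rational blow-down, Milnor fibers, degenerations of rational surfaces}

\begin{abstract}
In a rational symplectic $4$--manifold with $c_1^2\geq 0$, replace fillings of
singularity links (other than rational double points) by resolutions. We prove
that the result is always a projective surface with a holomorphic exceptional
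divisor. Consequently, rational homology disk Milnor fibers embed in such a
manifold exactly when they come from a projective degeneration.
\end{abstract}
\maketitle

\section{Introduction}

A rational blow-down exchanges a negative definite configuration of spheres in a
$4$--manifold for a rational homology disk. For linear configurations the
operation is due to Fintushel--Stern \cite{FS} and Park \cite{Park}, and its
symplectic version to Symington \cite{Sym}. Gay and Stipsicz \cite{GS} made it
symplectic for three families $\Gamma_{p,q,r}$, $\Delta_{p,q,r}$,
$\Lambda_{p,q,r}$ of star-shaped configurations found in \cite{SSW}. In all these
cases the disk is a Milnor fiber, so the surgery imitates the smoothing of a
singular complex surface. The singularities with rational homology disk
smoothings are now completely known \cite{SSW, BS, BPSS}. The imitation is more
flexible than the original: Beke, Plamenevskaya and Starkston \cite{BPS} found
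symplectic rational blow-downs that correspond to no smoothing.

The global problem is to decide which of these disks occur in a given symplectic
$4$--manifold, and whether degenerations account for all of them. Evans and Smith
\cite{ES} solved it for linear configurations in $\CP^2$, where the answer agrees
with the algebraic one of Manetti \cite{Man} and Hacking--Prokhorov \cite{HP}.
Their proof works in an orbifold, and so does not apply to the star-shaped
configurations, most of which are not even log canonical. On the algebraic side,
B\u adescu \cite{Bad} found the structure of normal degenerations of rational
surfaces with $K^2\geq 0$, and Canedo and Urz\'ua \cite{CU} recently listed the
degenerations of $\CP^2$ with rational singularities.

In this paper we show that, throughout B\u adescu's range, symplectic topology
produces no singular surfaces beyond the algebraic ones. No condition is placed
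on the shape of the resolution graphs or on the topology of the fillings.

\begin{defn}\label{d:setup}
{\rm
\begin{itemize}
\item Let $V$ be a normal complex surface singularity. A \emph{filling of $V$ in}
a symplectic $4$--manifold $(Z,\omega)$ is a compact connected codimension zero
submanifold $B\subset Z$ whose boundary is $\omega$--convex and contactomorphic
to the link of $V$ with its canonical contact structure.
\item Let $B_1,\ldots,B_k$ ($k\geq 1$) be disjoint fillings of $V_1,\ldots,V_k$.
Replace each $B_i$ by a neighbourhood $N_i$ of the exceptional divisor in the
minimal good resolution of $V_i$. This gives a symplectic manifold
$(X,\omega_X)$ containing the union $D=\bigcup D_j$ of all exceptional curves. We
call $(X,D)$ the \emph{resolution} of $Z$ along the $B_i$.
\end{itemize}
}
\end{defn}

If the $B_i$ are rational homology disks, then $Z$ is a symplectic rational
blow-down of $X$ along $D$, and every such blow-down arises in this way.

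\begin{thm}\label{t:main}
Let $(Z,\omega)$ be a rational symplectic $4$--manifold with $c_1^2(Z)\geq 0$, and
let $(X,D)$ be its resolution along disjoint fillings of singular points
$V_1,\ldots,V_k$, none of which is a rational double point. Then $X$ has a complex
structure making it a projective surface and $D$ a divisor. Its K\"ahler forms
are joined to $\omega_X$ by symplectic forms for which all $D_j$ are symplectic.
The surface $X$ has a ruling, with fiber class $F$, such that one of the
following holds:
\begin{enumerate}
\item[(A)] $X$ is rational, all $V_i$ are rational singularities,
$D\cdot F\leq 2$, and $D$ is contained in an effective anticanonical divisor;
\item[(B)] the base has positive genus, and $D$ consists of one section and of
curves contained in fibers.
\end{enumerate}
\end{thm}

The hypothesis says that $Z$ is $S^2\times S^2$ or
$\CP^2\# n\overline{\CP}{}^2$ with $n\leq 9$; the form $\omega$ is arbitrary. The
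two alternatives are the symplectic counterparts of the two cases in \cite{Bad}.
In case (A), contracting $D$ gives a normal projective surface $W$ whose smooth
locus is diffeomorphic to $Z-\bigcup B_i$. Smoothing $W$ then solves the embedding
problem. Recall that a singularity is \emph{taut} if it is determined by its
resolution graph \cite{Lau}; all quotient singularities are taut.

\begin{thm}\label{t:milnor}
Suppose that each of $V_1,\ldots,V_k$ either admits a rational homology disk
smoothing, or is taut and not a rational double point. Fix a smoothing of each
$V_i$, with Milnor fiber $M_i$, and let $0\leq d\leq 9$. The following are
equivalent:
\begin{enumerate}
\item some rational symplectic $4$--manifold with $c_1^2=d$ contains disjoint
fillings of the $V_i$ diffeomorphic to the $M_i$;
\item there is a flat projective family over a disk whose general fiber is a
smooth rational surface with $K^2=d$, whose central fiber has exactly the
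singularities $V_1,\ldots,V_k$, and which induces the given smoothings.
\end{enumerate}
\end{thm}

For monotone forms the singular surface is itself a del Pezzo surface.

\begin{thm}\label{t:monotone}
In Theorem~\ref{t:main}, suppose that $[\omega]=c_1(Z)$, that the links are
rational homology spheres, and that $\omega$ is exact on each $B_i$. Then the
complex structure can be chosen so that $-K_W$ is ample and $K_W^2=c_1^2(Z)$.

In particular, rational homology disk Milnor fibers of taut singularities embed
disjointly in a monotone del Pezzo surface of degree $d$ if and only if these
singularities form the singular set of a $\Q$--Gorenstein degeneration $W$ of
degree $d$ del Pezzo surfaces with $-K_W$ ample.
\end{thm}

Here are two concrete consequences. The second extends to all singularity links,
for the canonical contact structure, the non-embedding theorem for Brieskorn
spheres in $\mathbb R^4$ of Mark and Tosun \cite{MT}.

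\begin{cor}\label{c:concrete}
\begin{enumerate}
\item Among the singularities with a rational homology disk smoothing that are
not cyclic quotients, exactly four have such a Milnor fiber embedded in $\CP^2$:
those with graphs $\Delta_{3,4,4}$, $\Delta_{0,1,4}$, $\Lambda_{0,2,0}$ and, in the
notation of \cite{CU}, $\mathcal C^3_3(4)$.
\item If a singularity link with its canonical contact structure is an integral
homology sphere and is of contact type in a rational symplectic $4$--manifold with
$c_1^2\geq 0$, then it is $S^3$ or the Poincar\'e sphere.
\end{enumerate}
\end{cor}

The proof of Theorem~\ref{t:main} consists of three steps:
\begin{enumerate}
\item $X$ has a pseudoholomorphic ruling adapted to $D$;
\item $D$ meets a fiber at most twice;
\item a ruling with this property can be made holomorphic.
\end{enumerate}

Steps (1) and (3) are carried out in Section~\ref{s:ruling}. They rest on
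McDuff's theory \cite{McD} and on blowing down in the presence of singular curves,
as in Golla--Starkston \cite{GoS}. For anticanonical cycles of spheres, a K\"ahler
realization was obtained earlier by Li and Mak \cite{LM}.

Step (2) is the main point. For a degeneration, as in \cite{Bad, Man},
semicontinuity of $h^0(-K)$ provides an anticanonical curve on the central fiber.
We have no family, and we use in its place the inequality for Heegaard Floer
correction terms, which is an equality for resolutions of rational singularities.
(Borodzik and Livingston \cite{BL} used correction terms in place of
Riemann--Roch in a related way.) The resulting anticanonical curve must contain
every component of $D$, and it meets a fiber twice.

We do not claim that the $B_i$ are Milnor fibers. This is false in general, since
one of the disks of \cite{BPS} embeds in $\CP^2$ \cite{CU}. The classification of
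all plumbings that can be blown down symplectically, in arbitrary ambient
manifolds, is not settled here.

\section{Rulings adapted to a configuration}\label{s:ruling}

The result of this section is more general than we need: $D$ is not assumed to be
negative definite. Let $(X,\omega)$ be a closed symplectic $4$--manifold, $J$ a tame
almost complex structure, and $D$ a normal crossing union of smooth
$J$--holomorphic curves near which $J$ is integrable. We call an almost complex
structure \emph{admissible} if it is joined to $J$ by a finite sequence of
structures, all making $D$ holomorphic, in which any two consecutive ones are
tamed by a common symplectic form. The forms taming a given structure are a convex
set. So a form taming an admissible structure is joined to $\omega$ by symplectic
forms for which the components of $D$ are symplectic.

\begin{thm}\label{t:ruling}
Suppose that $(X,\omega)$ is a blow-up of an $S^2$--bundle over a surface of genus
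$g$. Then there is a class $F\in H_2(X;\Z)$ with the following properties.
\begin{enumerate}
\item For some admissible structure, $F$ is represented by an embedded holomorphic
sphere of square zero.
\item The components of $D$ orthogonal to $F$ form a disjoint union of trees of
spheres. All other components have genus at least $g$.
\item If $D\cdot F\leq 3$, then some admissible structure is integrable and makes
$X$ a projective surface with a ruling of fiber class $F$.
\end{enumerate}
\end{thm}

We will use two local modifications.

\begin{lem}\label{l:integrable}
Let $E$ be an embedded curve, holomorphic for a tame $J$ which is integrable near
a finite set $T\subset E$. Then $J$ can be changed in an arbitrarily thin
neighbourhood of $E$, and not near $T$, to a tame structure which is integrable
near $E$ and keeps $E$ holomorphic.
\end{lem}

\begin{proof}
Near $T$ take holomorphic charts in which $E$ is a coordinate axis. Choose a complex
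splitting $TX|_E=TE\oplus\nu$, a holomorphic structure on $\nu$, and a tubular
neighbourhood map inducing the splitting, all standard in these charts. The
complex structure of the total space of $\nu$ agrees with $J$ near $T$ and on
$TX|_E$. It is therefore $C^0$--close to $J$ near $E$, and we interpolate.
\end{proof}

\begin{lem}\label{l:contract}
Let $E$ be an exceptional sphere, holomorphic for a tame $J$ which is integrable
near $E$, and let $\pi\colon X\to X'$ be its complex contraction. Then the induced
structure $J'$ on $X'$ is tamed by a symplectic form. If two structures on $X'$
agree with $J'$ near $\pi(E)$ and are tamed by a common symplectic form, the same
holds for their lifts to $X$.
\end{lem}

\begin{proof}
Identify a neighbourhood of $E$ with a neighbourhood of the zero section of
$\mathcal O(-1)$. Let $\omega_1$ be the sum of the pull-backs of $\omega|_E$ and of
the standard form on $\C^2$; it is K\"ahler. We have $\omega-\omega_1=d\gamma$ with
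$|\gamma|=O(r)$, where $r$ is the distance to $E$. Take a cut-off function $\chi$
which is $0$ near $E$, is $1$ outside a small neighbourhood, and satisfies
$|d\chi|\leq\delta/r$. For small $\delta$ the form
\[
\omega_1+d(\chi\gamma)=(1-\chi)\omega_1+\chi\omega+d\chi\wedge\gamma
\]
tames $J$. On the punctured ball around $\pi(E)$, the form $\omega_1$ has a strictly
plurisubharmonic potential tending to $-\infty$ at the puncture. Its regularized
maximum with $|z|^2-c$, for large $c$, gives the required form on $X'$.

For the last statement, let $\Omega$ be the common taming form. Let $\eta$ be a
closed $(1,1)$--form supported near $E$ and positive on $E$. Then
$\pi^*\Omega+\epsilon\eta$ tames both lifts for small $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ruling}]
We blow down inductively. At each stage we have a tame structure, a holomorphic
curve $C$ (the image of $D$), and a finite set $S$ consisting of the images of the
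singular points of $D$ and of the contracted spheres. The structure is integrable
near $C\cup S$.

If $b_2\geq 3$, an exceptional class of minimal area has an embedded holomorphic
representative $E$, for every tame structure \cite[Lemma~1.2]{Pin}. If $E$ is not
a component of $C$, apply Lemma~\ref{l:integrable} with $T=E\cap(C\cup S)$; this
changes nothing near $C\cup S$. Now contract $E$ using Lemma~\ref{l:contract}. By
the same lemma, every change made so far lifts to an admissible structure on $X$.

We arrive at an $S^2$--bundle $X_0$. It has a class $F$ such that, for every tame
structure, the holomorphic spheres in class $F$ are the fibers of a smooth
fibration $f\colon X_0\to\Sigma$ \cite{McD, AM, Zh}. A fiber missing $S$ lifts to
$X$, which proves (1). A component of $D$ orthogonal to $F$ lies in the total
transform of a fiber, and this is a tree of spheres. On any other component, $f$
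induces a branched covering of $\Sigma$. This proves (2).

For (3), let $H\subset C$ be the union of the components that are not fibers. Call
a fiber \emph{special} if it lies in $C$, meets $S$, or passes through a
ramification point of $f$ on $H$. By Lemma~\ref{l:integrable} we make the structure
integrable near the special fibers, without changing it near $C\cup S$. This
changes $f$, but the special fibers remain fibers and keep their local
intersection numbers with the branches of $H$. By the Riemann--Hurwitz formula they
still account for all the ramification. Hence, away from them, $H$ is an unbranched
multisection of degree $D\cdot F\leq 3$.

Near a special fiber, the deformations of that fiber form a holomorphic product
of a disk with $\CP^1$, and they are the fibers of $f$. Give $\Sigma$ any complex
structure, compatible with its orientation, that extends the structures on these
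disks. The complex structures of the fibers make $f$ a $\CP^1$--bundle with group
$PGL_2(\C)$. Since $\Sigma$ is a curve, any connection on this bundle defines an
integrable structure $J_0$ on $X_0$ for which $f$ is holomorphic.

The condition that $H$ be $J_0$--holomorphic is an affine condition on the
$(0,1)$--part of the connection. Near the special fibers it is satisfied by the
product connection. Elsewhere it is locally solvable, because a holomorphic vector
field on $\CP^1$ can take arbitrary values at three distinct points. A partition
of unity on $\Sigma$ now gives a $J_0$ which makes $C$ holomorphic and agrees with
the previous structure near the special fibers.

Let $\Omega$ tame the previous structure, and let $\sigma$ be an area form on
$\Sigma$. Then $\Omega+nf^*\sigma$ tames the previous structure for all $n\geq 0$.
For large $n$ it also tames $J_0$, since $f$ is $J_0$--holomorphic and $\Omega$ is
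positive on its fibers. So the lift of $J_0$ to $X$ is admissible. It is a blow-up
of a geometrically ruled surface, hence projective.
\end{proof}

\begin{rem}\label{r:free}
{\rm The complex structure of $\Sigma$ was arbitrary outside small disks. When
$g=0$ we may therefore place the special fibers over any prescribed distinct
points of $\CP^1$.}
\end{rem}

\section{Anticanonical curves on the resolution}

From now on $Z$, $B=\bigcup B_i$, $N=\bigcup N_i$ and $(X,D)$ are as in
Theorem~\ref{t:main}. We identify $H^2$ with $H_2$ and write $K=-c_1(X)$.

We first make the symplectic form on $X$ precise. Embed $V_i$ in some $\C^n$, and
let $N_i$ be the preimage of a small ball in the resolution. The pull-back of the
standard form, plus a small multiple of a suitable curvature form supported near
$D$, is a K\"ahler form $\omega_N$. It has convex boundary and induces the
canonical contact structure.

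Inside $B$ choose a collar $((-\delta,0]\times\partial B,\,d(e^t\alpha))$, and let
$Z_0$ be the closure of the union of $Z-B$ and this collar. We obtain $X$ by
joining $(N,\epsilon\omega_N)$ to $Z_0$ through a piece of the symplectization,
for small $\epsilon>0$ (see \cite{Etn}). Extend the complex structure near $D$ to
a tame structure on $X$. Admissibility refers to this structure. A class is
\emph{effective} for an almost complex structure if it is a non-negative integral
combination of holomorphic curves.

\begin{thm}\label{t:anti}
The manifold $X$ is a blow-up of an $S^2$--bundle. If $X$ is rational, then all
$V_i$ are rational singularities, and for every admissible structure
\[
-K=C+G,
\]
where $C$ is a non-zero effective curve with no component in $D$, and $G$ is an
integral cycle supported on $D$ with all coefficients at least $1$.
\end{thm}

Two standard facts will be used repeatedly. First, if $b^+=1$, call a class
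\emph{forward} if it is non-zero, has non-negative square and pairs positively
with the symplectic class. Two forward classes have non-negative product, and the
product vanishes only if they are proportional and of square zero. Second, by the
\emph{negativity lemma}, a real cycle $\Theta$ supported on $D$ with
$\Theta\cdot D_j\leq 0$ for all $j$ has non-negative coefficients. These are
positive on each connected component of $D$ where some inequality is strict.

Let $\Delta$ be the rational cycle on $D$ with $(K+\Delta)\cdot D_j=0$ for all $j$,
and write
\begin{equation}\label{e:P}
-K=P+\Delta .
\end{equation}

\begin{lem}\label{l:forward}
The intersection form of $B$ is negative semidefinite, $X$ is a blow-up of an
$S^2$--bundle, and $P$ is forward.
\end{lem}

\begin{proof}
Let $\omega_0$ be the closed form supported in $Z_0$ which equals $\omega$ outside
$B$ and $d(\rho(t)e^t\alpha)$ on the collar, where $\rho$ increases from $0$ to
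$1$. It defines a class on both $Z$ and $X$. We have $[\omega_0]^2>0$ and
$[\omega_0]\cdot[\omega]=[\omega_0]^2$, so $[\omega_0]$ is forward on $Z$. The
classes coming from $H_2(B)$ are orthogonal to it, which proves the first claim.

As $Z$ is rational and $c_1^2(Z)\geq 0$, the class $c_1(Z)$ is forward. Hence
\[
c_1(X)\cdot[\omega_0]=c_1(Z)\cdot[\omega_0]>0 .
\]
Now $[\omega_X]=[\omega_0]+\epsilon a$ for a fixed class $a$ supported in $N$. So
$c_1(X)\cdot[\omega_X]>0$ for small $\epsilon$. By the theorem of Liu and
Ohta--Ono \cite{Liu, OO}, $X$ is a blow-up of $\CP^2$ or of an $S^2$--bundle. It is
not $\CP^2$ itself, since $D$ is non-empty.

The class $P$ vanishes on $N$, so it is the extension by zero of a class in
$H^2(Z_0,\partial Z_0;\Q)$ lifting $c_1(Z_0)$. Extending the same class to $Z$, we
get $c_1(Z)=P+b$ with $b$ coming from $H_2(B;\Q)$. Therefore
$P^2=c_1^2(Z)-b^2\geq 0$. Also $P\cdot[\omega_0]>0$, and $[\omega_0]$ is forward on
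$X$. So $P$ is forward.
\end{proof}

\begin{lem}\label{l:rr}
Suppose that $X$ is rational.
\begin{enumerate}
\item Let $A\in H_2(X;\Z)$ satisfy $A^2-K\cdot A\geq 0$. If $K-A$ is not effective
for some admissible structure, then $A$ is effective for all of them.
\item A class congruent to a negative multiple of $P$ modulo the span of the $D_j$
is not effective for any admissible structure.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Here $b^+=1$ and $b_1=0$. By the wall crossing formula \cite{LL1} and
conjugation symmetry, one of $A$ and $K-A$ has non-zero Seiberg--Witten invariant
in the symplectic chamber. This chamber depends only on the deformation class of
the form. A class with non-zero invariant is effective for every tame structure,
by Taubes's theorem \cite{Tau, LL2} and Gromov compactness.

(2) Let $\omega'$ tame the structure, and let $w=[\omega']+\sum a_jD_j$ be the
projection of $[\omega']$ orthogonal to $D$. By the negativity lemma $a_j\geq 0$.
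Thus $w$ is zero on the $D_j$ and positive on every other irreducible curve. It is
forward and $w^2>0$, so $w\cdot P>0$. The class in question is negative on $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:anti}]
The first claim is part of Lemma~\ref{l:forward}. Suppose that $X$ is rational.

If some $V_i$ is not rational, Artin's criterion \cite{Ar2} gives an integral cycle
$\Theta>0$ on $D$ with $\Theta^2+K\cdot\Theta\geq 0$. The class $A=K+\Theta$
satisfies $A^2-K\cdot A\geq 0$, and $K-A=-\Theta$ is not effective. So $A$ is
effective, contradicting Lemma~\ref{l:rr}(2). Hence all $V_i$ are rational.

In particular the links $Y_i$ are rational homology spheres, and the $D_j$ are
spheres with $D_j^2\leq -2$. Since $b_1(Z)=0$, we have $b_1(B_i)=0$, and each $B_i$
is negative definite by Lemma~\ref{l:forward}.

Let $\s$ be the canonical spin$^c$ structure of $Z$ twisted by $c_1(Z)$, so that
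$c_1(\s)=3c_1(Z)$, and put $\t_i=\s|_{Y_i}$. The inequality of Ozsv\'ath and
Szab\'o \cite[Theorem~9.6]{OSz} gives
\[
c_1(\s|_{B_i})^2+b_2(B_i)\leq 4d(Y_i,\t_i).
\]
For a rational graph, N\'emethi \cite[Theorem~8.3]{Nem} showed that every spin$^c$
structure on the link has an extension to the plumbing that attains this bound.
So there is an extension $\s_i$ of $\t_i$ over $N_i$ with
\[
c_1(\s_i)^2+b_2(N_i)=4d(Y_i,\t_i).
\]
Glue the $\s_i$ to $\s|_{Z_0}$ to get a spin$^c$ structure $\s_X$ on $X$. It is the
canonical one twisted by some class $A$, so $c_1(\s_X)=-K+2A$. Both $X$ and $Z$
satisfy $c_1^2=9-b^-$. Therefore
\begin{align*}
4(A^2-K\cdot A)&=c_1(\s_X)^2+b^-(X)-9\\
&\geq c_1(\s)^2+b^-(Z)-9=8c_1^2(Z)\geq 0 .
\end{align*}

The integral classes $A$ and $-K$ have the same restriction to $Z_0$. Their
difference thus comes from $H^2(X,Z_0;\Z)\cong H_2(N;\Z)$; that is, it is an
integral cycle on $D$. In particular $K-A$ is congruent to $-2P$ modulo the $D_j$,
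and Lemma~\ref{l:rr} shows that $A$ is effective.

Separating the components that lie in $D$, we obtain $-K=C+G$. Here $C$ is effective
with no component in $D$, and $G$ is an integral cycle on $D$, a priori of either
sign. We have $C\neq 0$ because $P\neq 0$. By \eqref{e:P},
\[
(G-\Delta)\cdot D_j=-C\cdot D_j\leq 0 ,
\]
so $G\geq\Delta$ by the negativity lemma. Finally
$\Delta\cdot D_j=D_j^2+2\leq 0$. Since no $V_i$ is a rational double point, this
inequality is strict somewhere on each connected component of $D$. So all
coefficients of $\Delta$ are positive, and those of the integral cycle $G$ are at
least $1$.
\end{proof}

\section{The proofs of the main theorems}

Let $F$ be the class given by Theorem~\ref{t:ruling}. Call $D_j$ \emph{horizontal}
if $D_j\cdot F>0$.

\begin{lem}\label{l:less}
We have $\Delta\cdot F<2$.
\end{lem}

\begin{proof}
This is clear if no component is horizontal. Otherwise $P$, which is orthogonal
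to $D$, is not proportional to $F$. Both classes are forward, so $P\cdot F>0$. Now
use \eqref{e:P} and $-K\cdot F=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose first that $X$ is rational. Apply Theorem~\ref{t:anti} to the structure of
Theorem~\ref{t:ruling}(1). Positivity of intersections gives
\[
2=-K\cdot F=C\cdot F+G\cdot F\geq D\cdot F .
\]
So Theorem~\ref{t:ruling}(3) provides the complex structure. Applying
Theorem~\ref{t:anti} to this structure gives the anticanonical divisor, because
homologous divisors on a rational surface are linearly equivalent. This is
case (A).

Now let the base have genus $g>0$. If no component were horizontal, all links
would be rational homology spheres by Theorem~\ref{t:ruling}(2), and we would have
$b_1(X)\leq b_1(Z)=0$. So horizontal components exist, and they have positive
genus.

Such a curve $E$ survives on the minimal resolution of its singularity, with the
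same coefficient $a$ in $\Delta$. On the minimal resolution $\Delta\geq 0$, and
$(K+E)\cdot E\geq 0=(K+\Delta)\cdot E$. Hence
\[
(a-1)E^2\leq(\Delta-E)\cdot E\leq 0 ,
\]
so $a\geq 1$. By Lemma~\ref{l:less} there is exactly one horizontal component, and
it has degree one. Theorem~\ref{t:ruling}(3) applies again and gives case (B).
\end{proof}

For Theorem~\ref{t:milnor} we need to control the analytic types. By
\cite[Section~1]{BPSS}, a singularity with a rational homology disk smoothing is
either taut, or has a star-shaped graph with four legs. In the second case it is
determined by the graph and the cross ratio of the four points on the central
curve.

\begin{lem}\label{l:cross}
In case (A), suppose that some of the graphs are star-shaped with four legs. Then
the admissible complex structure can be chosen so that their central curves have
any prescribed cross ratios.
\end{lem}

\begin{proof}
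Let $E$ be such a central curve. Its coefficient in $\Delta$ is
$1+(2-\sum 1/n_i)/e\geq 1$, where the $n_i\geq 2$ are the determinants of the legs
and $-e<0$ is the self-intersection of $E$ after the legs are contracted. Since
$\Delta\geq 0$, Lemma~\ref{l:less} shows that at most one central curve is
horizontal, and that it is then a section. Its four points lie on distinct special
fibers, so Remark~\ref{r:free} takes care of it.

The other central curves lie in fibers. Consider the blow-ups leading from $X_0$ to
$X$. At each stage take the curve formed by the proper transform of $H$ and the
total transforms of the special fibers. Every center is either a singular point
of this curve or a smooth point of it on a fiber component. The centers of the
second kind can be moved freely on their components. This gives a connected family
of pairs $(X,D)$, all of them admissible.

When a fiber component first appears, it contains at most three singular points of
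the curve. Indeed, since $H\cdot F\leq 2$, an original fiber contains at most two.
Through a center there pass either one fiber component and at most two branches of
$H$, or two fiber components and at most one branch.

So at most three points of a central curve $E$ are forced, and those of its four
points that are not forced are free centers. If three of the four are forced, the
fourth realizes any cross ratio. If fewer are forced, the solutions with a given
cross ratio form a family in which all the free points move, so we can also avoid
the remaining forced points. We make these choices in the order in which the
central curves appear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:milnor}]
Assume (2), and give a fiber close to the central one the Fubini--Study form. Its
intersections with small round balls centered at the singular points are the
Milnor fibers. They have convex boundary and induce the canonical contact
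structures. This gives (1).

Assume (1). The exceptional curves of the $V_i$ are all rational \cite{Lau, BPSS},
so we are in case (A). Contracting $D$ gives a normal projective surface $W$
\cite{Ar1}. By tautness and Lemma~\ref{l:cross}, we may assume that its
singularities are $V_1,\ldots,V_k$. By Theorem~\ref{t:anti}, $-K_W$ is effective and
non-zero.

The rest follows \cite{Man, HP}. The group $H^2(W,T_W)$ is dual to
$\operatorname{Hom}(T_W,\omega_W)$. Multiplication by a section of $-K_W$ embeds
the latter in the space of holomorphic $1$--forms on the smooth locus of $W$. Such
forms extend to $X$, because the singularities are rational \cite{KS}, and so they
vanish. Thus $H^2(W,T_W)=0$. It follows that any deformations of the singular
points extend to a deformation of $W$ \cite[Proposition~6.4]{Wa}. Extend the given
smoothings. The resulting family is projective, since $H^2(W,\mathcal O_W)=0$.

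Let $W_t$ be a general fiber and $L$ a relatively ample line bundle. Constancy of
the Hilbert polynomial gives $K_{W_t}\cdot L=K_W\cdot L<0$, and semicontinuity
gives $q(W_t)=0$. So $W_t$ is rational. Finally
\[
b_2(W_t)=b_2(X)-b_2(N)+\textstyle\sum b_2(M_i)=b_2(Z),
\]
so $K_{W_t}^2=d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:monotone}]
The links are rational homology spheres, so we are in case (A). In the notation of
Lemma~\ref{l:forward}, the hypotheses give $b=0$ and $[\omega_0]=P$. Hence
$K_W^2=P^2=c_1^2(Z)>0$. Moreover, $P$ is the class $w$ of Lemma~\ref{l:rr}(2) for
the form $\omega_X$. By the Nakai--Moishezon criterion, it suffices to choose the
complex structure so that $P\cdot E>0$ for every irreducible curve $E\not\subset D$.

Suppose first that $E^2-K\cdot E\geq 0$. Since $K$ is not effective on the rational
surface $X$, neither is $K-E$. By Lemma~\ref{l:rr}(1), the class $E$ is also
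effective for the original $\omega_X$--tame structure. So $P\cdot E>0$ unless the
class $E$ lies in the span of the $D_j$. In that case the inequalities
$E\cdot D_j\geq 0$ and the negativity lemma would make $E$ a non-positive
combination of the $D_j$, which is impossible.

It remains to remove the curves $E\not\subset D$ with $E^2-K\cdot E<0$. Let $C+G$ be
the anticanonical divisor of Theorem~\ref{t:anti}. If $E$ is not one of its
components, then $K\cdot E\leq 0$, and adjunction makes $E$ a smooth rational
$(-2)$--curve. If it is a component, then
$p_a(E)=h^0(K+E)\leq h^0(-G)=0$. In both cases $E$ is a smooth rational curve with
$E^2\leq -2$, so $H^1(E,N_E)\neq 0$.

Let $\mathcal S$ be the kernel of $T_X(-\log D)\to N_E$. The group $H^2(\mathcal S)$
is dual to $\operatorname{Hom}(\mathcal S,K)$. Multiplication by a section of $-K$
vanishing on $D$ embeds the latter in $H^0(\Omega^1_X(\log E))$. This space is zero,
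since $q(X)=0$ and $[E]\neq 0$. So $H^2(\mathcal S)=0$, and in the same way
$H^2(T_X(-\log D))=0$.

The deformation space of $(X,D)$ is therefore smooth, and the obstruction map
\[
H^1(T_X(-\log D))\longrightarrow H^1(E,N_E)
\]
is surjective. Thus $E$ persists only over a proper analytic subset. The same
argument applies at every nearby point of the deformation space, and there are
countably many classes to consider. So a very general small deformation contains
no such curve. This proves the first statement.

For the second, tautness identifies the singularities of $W$, and we smooth them as
in the previous proof. Rational homology disk smoothings are $\Q$--Gorenstein
\cite{Wa2, BPSS}, so $-K$ stays ample on nearby fibers. Conversely, given such a
degeneration, embed it by a multiple of $-K$. The Fubini--Study form on a nearby
fiber is then monotone, and the Milnor fibers embed as before.
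\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:concrete}]
(1) By Theorem~\ref{t:milnor}, an embedded Milnor fiber gives a degeneration of
$\CP^2$ with this singularity as its only singular point, and conversely. Canedo
and Urz\'ua \cite[Theorem~1.1]{CU} classify the degenerations of $\CP^2$ with
rational singularities, assuming Wahl's conjecture, which is proved in
\cite{BPSS}. Exactly the four listed singularities occur besides cyclic quotients,
and each occurs as the only singular point of a degeneration.

(2) The hypersurface separates, so it bounds a filling on its convex side. Suppose
that the singularity is neither a smooth point nor a rational double point. Then
Theorem~\ref{t:main} shows that it is rational, case (B) being excluded by the
homology of the link. So it is rational in every case. The only rational
singularity whose link is an integral homology sphere is $E_8$ \cite{Br}.
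\end{proof}

\begin{rem}
{\rm Rational double points are excluded because their curves have coefficient
zero in $\Delta$, so the anticanonical curve need not contain them. The inequality
$c_1^2(Z)\geq 0$ is what makes $P$ forward and $A$ effective. Without it,
Theorem~\ref{t:ruling} still gives a complex structure whenever $X$ is rational or
ruled and $D\cdot F\leq 3$, but we have no bound on $D\cdot F$.}
\end{rem}

\begin{thebibliography}{BPSS}

\bibitem[AM]{AM} M. Abreu and D. McDuff, \emph{Topology of symplectomorphism
groups of rational ruled surfaces}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Ar1]{Ar1} M. Artin, \emph{Some numerical criteria for contractability of
curves on algebraic surfaces}, Amer. J. Math. 84 (1962).

\bibitem[Ar2]{Ar2} M. Artin, \emph{On isolated rational singularities of
surfaces}, Amer. J. Math. 88 (1966).

\bibitem[Ba]{Bad} L. B\u adescu, \emph{Normal projective degenerations of rational
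and ruled surfaces}, J. Reine Angew. Math. 367 (1986).

\bibitem[BPSS]{BPSS} M. Beke, H. Park, D. Shin and A. Stipsicz, \emph{Normal
complex surface singularities with rational homology disk smoothings},
arXiv:2610.20991.

\bibitem[BPS]{BPS} M. Beke, O. Plamenevskaya and L. Starkston, \emph{An unexpected
rational blowdown}, arXiv:2510.00115.

\bibitem[BS]{BS} M. Bhupal and A. Stipsicz, \emph{Weighted homogeneous
singularities and rational homology disk smoothings}, Amer. J. Math. 133 (2011).

\bibitem[BL]{BL} M. Borodzik and C. Livingston, \emph{Heegaard Floer homology and
rational cuspidal curves}, Forum Math. Sigma 2 (2014).

\bibitem[Br]{Br} E. Brieskorn, \emph{Rationale Singularit\"aten komplexer
Fl\"achen}, Invent. Math. 4 (1968).

\bibitem[CU]{CU} M. Canedo and G. Urz\'ua, \emph{Degenerations of the complex
projective plane with only rational singularities}, arXiv:2607.19348.

\bibitem[Et]{Etn} J. Etnyre, \emph{Symplectic convexity in low-dimensional
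topology}, Topology Appl. 88 (1998).

\bibitem[ES]{ES} J. Evans and I. Smith, \emph{Markov numbers and Lagrangian cell
complexes in the complex projective plane}, Geom. Topol. 22 (2018).

\bibitem[FS]{FS} R. Fintushel and R. Stern, \emph{Rational blowdowns of smooth
$4$--manifolds}, J. Differential Geom. 46 (1997).

\bibitem[GS]{GS} D. Gay and A. Stipsicz, \emph{Symplectic rational blow-down along
Seifert fibered $3$--manifolds}, Int. Math. Res. Not. (2007).

\bibitem[GoS]{GoS} M. Golla and L. Starkston, \emph{The symplectic isotopy problem
for rational cuspidal curves}, Compos. Math. 158 (2022).

\bibitem[HP]{HP} P. Hacking and Y. Prokhorov, \emph{Smoothable del Pezzo surfaces
with quotient singularities}, Compos. Math. 146 (2010).

\bibitem[KS]{KS} S. Kebekus and C. Schnell, \emph{Extending holomorphic forms from
the regular locus of a complex space to a resolution of singularities}, J. Amer.
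Math. Soc. 34 (2021).

\bibitem[La]{Lau} H. Laufer, \emph{Taut two-dimensional singularities}, Math. Ann.
205 (1973).

\bibitem[LL1]{LL1} T.-J. Li and A. Liu, \emph{General wall crossing formula}, Math.
Res. Lett. 2 (1995).

\bibitem[LL2]{LL2} T.-J. Li and A. Liu, \emph{The equivalence between SW and Gr in
the case where $b^+=1$}, Int. Math. Res. Not. (2001).

\bibitem[LM]{LM} T.-J. Li and C. Y. Mak, \emph{Symplectic log Calabi--Yau
surface---deformation classes}, Adv. Theor. Math. Phys. 20 (2016).

\bibitem[Li]{Liu} A. Liu, \emph{Some new applications of general wall crossing
formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).

\bibitem[Ma]{Man} M. Manetti, \emph{Normal degenerations of the complex projective
plane}, J. Reine Angew. Math. 419 (1991).

\bibitem[MT]{MT} T. Mark and B. Tosun, \emph{On contact type hypersurfaces in
$4$--space}, Invent. Math. 228 (2022).

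\bibitem[Mc]{McD} D. McDuff, \emph{The structure of rational and ruled symplectic
$4$--manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Ne]{Nem} A. N\'emethi, \emph{On the Ozsv\'ath--Szab\'o invariant of
negative definite plumbed $3$--manifolds}, Geom. Topol. 9 (2005).

\bibitem[OO]{OO} H. Ohta and K. Ono, \emph{Notes on symplectic $4$--manifolds with
$b_2^+=1$, II}, Internat. J. Math. 7 (1996).

\bibitem[OSz]{OSz} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer
homologies and intersection forms for four-manifolds with boundary}, Adv. Math.
173 (2003).

\bibitem[Pa]{Park} J. Park, \emph{Seiberg--Witten invariants of generalised
rational blow-downs}, Bull. Austral. Math. Soc. 56 (1997).

\bibitem[Pi]{Pin} M. Pinsonnault, \emph{Maximal compact tori in the Hamiltonian
group of $4$--dimensional symplectic manifolds}, J. Mod. Dyn. 2 (2008).

\bibitem[SSW]{SSW} A. Stipsicz, Z. Szab\'o and J. Wahl, \emph{Rational blowdowns and
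smoothings of surface singularities}, J. Topol. 1 (2008).

\bibitem[Sy]{Sym} M. Symington, \emph{Generalized symplectic rational blowdowns},
Algebr. Geom. Topol. 1 (2001).

\bibitem[Ta]{Tau} C. Taubes, \emph{SW $\Rightarrow$ Gr: from the Seiberg--Witten
equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).

\bibitem[Wa1]{Wa} J. Wahl, \emph{Smoothings of normal surface singularities},
Topology 20 (1981).

\bibitem[Wa2]{Wa2} J. Wahl, \emph{Log-terminal smoothings of graded normal surface
singularities}, Michigan Math. J. 62 (2013).

\bibitem[Zh]{Zh} W. Zhang, \emph{Moduli space of $J$--holomorphic subvarieties},
Selecta Math. 27 (2021).

\end{thebibliography}

\end{document}
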